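# Quantum groups at roots of unity and three-manifolds with flat G-connections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simply connected complex simple group. We assemble the modules of the De Concini–Kac quantum group at a root of unity into a ribbon $G$-crossed category whose neutral component is the category of modules of the small quantum group. From it we construct Reshetikhin–Turaev invariants of links and 3-manifolds with flat $G$-connections, without phase ambiguity, and extend them to a TQFT. The existence theorem holds for every modular category, semisimple or not, with a measurable action of $G$. The obstruction cocycles can be chosen Borel measurable, and they then vanish for topological reasons.

## 1. Introduction

### 1.1 The problem and previous results

Gavarini and Halbout [GH] proved that conjugation by an $R$-matrix survives the limit in which a quantum group becomes the function algebra of the dual Poisson group $G^*$, although the $R$-matrix itself does not. The resulting braiding is that of Weinstein and Xu [EGH]. This is the formal version of a phenomenon found at roots of unity by Reshetikhin [Re] and Gavarini [Ga].

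The aim, mentioned in [GH] and developed by Kashaev and Reshetikhin [KR], is to turn these braidings into topological invariants. Since $G^*$ covers a dense open subset of $G$, the invariants should depend on a flat $G$-connection. This leads to two problems.

1. Build a ribbon $G$-crossed category from the De Concini–Kac quantum group. See [GP, Introduction] and [FL, §2.3].
2. Construct the corresponding invariants and TQFT for 3-manifolds with flat $G$-connections. This is proposed in [BGPR] and predicted on physical grounds in [CDGG]. Kinnear [Ki] constructs what should be the anomaly of this "as-yet-undefined TQFT".

The best previous results known to me are the following.

- **Trivial or abelian connections.** Invariants and TQFTs exist in all types [CGP, DGP, DGGPR].
- **Tangles.** The construction of [KR] treats generic connections, but it vanishes on links.
- **Links, $G=SL_2$.** Blanchet, Geer, Patureau-Mirand and Reshetikhin [BGPR] define invariants up to a root of unity. McPhail-Snyder and Reshetikhin [MR, Mc] remove the ambiguity for link and tangle exteriors, leaving general 3-manifolds open.
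- **3-manifolds, $G=PSL_2$.** The state sums of Baseilhac and Benedetti [BB] are defined up to a phase.
- **Turaev–Viro theories.** Costantino, Geer, Haïoun and Patureau-Mirand [CGHP] construct these from graded spherical categories. For the De Concini–Kac algebra the structure group is the solvable group $G^*$.

We solve both problems in every type.

### 1.2 Results

A *modular category* is a finite factorizable ribbon category over $\mathbb C$, not necessarily semisimple. A *ribbon $G$-crossed extension* of a modular category $\mathcal B$ [Tu, TV] is a pivotal tensor category
$$\mathcal C=\bigoplus_{g\in G}\mathcal C_g,\qquad \mathcal C_1=\mathcal B,\qquad \mathcal C_g\neq0,$$
with the following structure, extending that of $\mathcal B$:

- an action of $G$ by pivotal tensor functors $\varphi_g$, with $\varphi_g(\mathcal C_h)=\mathcal C_{ghg^{-1}}$;
- a $G$-equivariant crossed braiding $c_{X,Y}:X\otimes Y\to\varphi_g(Y)\otimes X$ for $X\in\mathcal C_g$, satisfying the two hexagon axioms, whose left and right curls $X\to\varphi_gX$ agree.

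Write $\operatorname{Aut}^{br}(\mathcal B)$ for the group of isomorphism classes of braided autoequivalences. A homomorphism $G\to\operatorname{Aut}^{br}(\mathcal B)$ is *Borel* if it has representatives whose structure constants are Borel functions on $G$ (see §2).

**Theorem A.** *Let $G$ be a connected, simply connected complex semisimple group and $\mathcal B$ a modular category. Every Borel homomorphism $G\to\operatorname{Aut}^{br}(\mathcal B)$ is induced by a ribbon $G$-crossed extension $\mathcal C$ of $\mathcal B$. The extension can be chosen with Borel structure constants. It is then unique up to twisting the associator by a Borel 3-cocycle $G^3\to\mathbb C^\times$.*

For simple $G$ these twists are classified by $\mathbb Z\oplus\mathbb C$, matching the two coupling constants of complex Chern–Simons theory.

**Theorem B.** *Let $\mathcal C$ be as in Theorem A.*

1. *There is an invariant $Z(M,T,\xi)\in\mathbb C$, where $M$ is a closed connected oriented 3-manifold, $T$ is a $\mathcal C$-colored ribbon graph with a projective edge, and $\xi$ is an arbitrary flat $G$-bundle on $M\setminus T$. For trivial $\xi$ it is the invariant of [DGGPR], up to normalization.*
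2. *$Z$ extends to a symmetric monoidal functor $\mathcal V$ from admissible cobordisms with flat $G$-bundles (§5.2) to finite-dimensional vector spaces.*
3. *If $\xi$ is a flat bundle on all of $M$, and $\mathcal C_g$ is semisimple for some holonomy $g$ of $\xi$, there is an invariant $Z(M,\xi)$ that needs no graph.*

Now let $G$ be simple of rank $r$. Let $\ell>1$ be odd, coprime to the determinant of the Cartan matrix, and coprime to 3 in type $G_2$. Let $u$ be the small quantum group and $U$ the simply connected De Concini–Kac algebra at a primitive $\ell$-th root of unity. For $x=(x_+,x_-)\in G^*$, let $U_x$ be the corresponding central quotient of $U$, and put $\pi(x)=x_-x_+^{-1}\in G$.

**Theorem C.** *Theorems A and B apply to $\mathcal B=u\text{-mod}$ with its quantum Frobenius action of $G$. Moreover:*

1. *There are equivalences $\Phi_x:U_x\text{-mod}\to\mathcal C_{\pi(x)}$ and natural isomorphisms*
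$$\Phi_{xy}(X\otimes Y)\cong\Phi_x(X)\otimes\varphi_{x_+}\Phi_y(Y).$$
2. *For regular semisimple $g$, the category $\mathcal C_g$ is semisimple with $\ell^r$ simple objects. Hence $Z(M,\xi)$ is defined whenever some holonomy is regular semisimple.*
3. *Let $\Sigma$ be a closed surface of genus $n\ge2$ with a flat bundle $\xi$ whose holonomies along the curves of some pants decomposition are regular semisimple. Then*
$$Z(S^1\times\Sigma,\xi)=\dim\mathcal V(\Sigma,\xi)=\ell^{(n-1)\dim G}.$$

Part 2 covers all Zariski dense representations. It also covers a lifted holonomy of any closed hyperbolic 3-manifold, composed with the principal homomorphism $SL_2\to G$.

The associator is obtained by an existence argument. I do not give a closed formula for it, prove holomorphic dependence on $\xi$, or compare $Z$ with the $SL_2$ invariants of [BB, Mc].

## 2. Borel cochains and Borel choices

The group $G$ is perfect and is generated by divisible subgroups. We shall often use the following consequence.

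**(G)** *Every homomorphism from $G$ to an abelian group is trivial, and so is every action of $G$ on a finite set.*

Let $H^n_b(G,A)$ be Moore's cohomology of Borel cochains $G^n\to A$, with trivial action on $A$.

**Lemma 2.1.** *For finite abelian $A$ we have $H^2_b(G,A)=H^3_b(G,A)=0$. Also*
$$H^2_b(G,\mathbb C^\times)=H^4_b(G,\mathbb C^\times)=0.$$
*If $G$ is simple, then $H^3_b(G,\mathbb C^\times)\cong\mathbb Z\oplus\mathbb C$.*

*Proof.* We use three known facts [Wi, AM].

- For countable discrete $A$, $H^n_b(G,A)=H^n(BG,A)$, where $BG$ is the classifying space of the Lie group.
- $H^n_b(G,\mathbb C)$ equals continuous cohomology.
- The sequence $0\to\mathbb Z\to\mathbb C\to\mathbb C^\times\to1$ gives a long exact sequence in $H_b^*$.

The space $BG$ is 3-connected, which proves the first assertion and gives $H^3(BG,\mathbb Z)=0$. The group $H_4(BG)=\pi_3(G)$ is free, so $H^5(BG,\mathbb Z)$ is torsion-free. It is therefore zero, because the rational cohomology of $BG$ lies in even degrees.

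By van Est's theorem, $H^*_b(G,\mathbb C)$ is the cohomology of the compact dual of the symmetric space of $G$. This compact dual is the compact form of $G$. Its cohomology is an exterior algebra on generators of odd degree at least 3, so it vanishes in degrees 2 and 4.

The long exact sequence now gives the second assertion. For simple $G$ it also gives $0\to\mathbb C\to H^3_b(G,\mathbb C^\times)\to\mathbb Z\to0$. ∎

To apply this lemma we put coordinates on categorical data. A finite linear abelian category is the category of modules over a finite-dimensional algebra. By the Eilenberg–Watts theorem, functors that are right exact in each variable are finite-dimensional bimodules, and natural transformations are bimodule maps. After choosing bases, a finite list of categories, objects, such functors and natural transformations is thus a point of a countable disjoint union of affine spaces. Its coordinates are its *structure constants*.

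Composition of functors is a relative tensor product. Give this space the lexicographically first basis extracted from the product basis. The new structure constants are then piecewise rational functions of the old ones. The same holds for the passage from an algebra $A$ in $\mathcal B$ to its category $\mathcal B_A$ of right modules, because a right exact monad on $R$-mod is just an algebra with a homomorphism from $R$.

It follows that invertibility of finitely many given transformations, and commutativity of finitely many given diagrams, define a countable union of constructible sets. Such a set is σ-compact, and so are its projections. All choices in §3 are subject to conditions of this kind.

**Lemma 2.2.** *Let $X,Y$ be countable disjoint unions of affine spaces, and let $E\subset X\times Y$ be σ-compact. If $f:G^n\to X$ is Borel and takes values in the projection of $E$, there is a Borel map $s:G^n\to Y$ such that $(f,s)$ takes values in $E$.*

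*Proof.* Write $E=\bigcup E_m$, with each $E_m$ compact and contained in one product of affine spaces. Given $x$, take the least $m$ for which the fibre of $E_m$ over $x$ is nonempty. For $k=0,1,\dots$, choose the first closed dyadic cube of side $2^{-k}$ that lies in the previously chosen cube and meets this fibre.

The set of $x$ whose fibre in $E_m$ meets a given cube is compact, so every choice is Borel in $x$. The cubes shrink to a point of the fibre, which is therefore a Borel function of $x$. Compose with $f$. ∎

## 3. Proof of Theorem A

### 3.1 Extension theory

Let $\mathcal M$ be an exact left $\mathcal B$-module category and $V\in\mathcal B$. The functor $V\otimes-$ has two module structures, given by $c_{V,W}$ and by $c_{W,V}^{-1}$. Call the resulting module functors $\alpha^+(V)$ and $\alpha^-(V)$. We regard $\mathcal M$ as a bimodule category, with right action given by $\alpha^+$.

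If $\mathcal M$ is invertible, both $\alpha^\pm:\mathcal B\to\operatorname{Fun}_{\mathcal B}(\mathcal M,\mathcal M)$ are equivalences. A monoidal isomorphism $\alpha^+\cong\alpha^-\circ\partial\mathcal M$ then defines a braided autoequivalence $\partial\mathcal M$. Let $\operatorname{Pic}(\mathcal B)$ be the group of invertible module categories, and $\operatorname{Inv}(\mathcal B)$ the finite abelian group of invertible objects. We use the following results.

**(P1)** The map $\partial:\operatorname{Pic}(\mathcal B)\to\operatorname{Aut}^{br}(\mathcal B)$ is an isomorphism. Indeed, [DN1, §4] identifies $\operatorname{Pic}(\mathcal B)$ with the braided autoequivalences of the center $\mathcal Z(\mathcal B)=\mathcal B\boxtimes\mathcal B^{rev}$ that are trivial on one factor, and $\partial$ with restriction to the other factor.

**(P2)** The invertible module categories are the $\mathcal B_A$ with $A$ an Azumaya algebra. Being Azumaya amounts to the invertibility of explicit morphisms. Module equivalences are invertible bimodules, and $\boxtimes_{\mathcal B}$ corresponds to the braided tensor product of algebras [DN1, §3]. Exactness of $\mathcal B_A$ is automatic, since $\alpha^+(Q)$ is a projective $A$-bimodule when $Q$ is projective.

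**(P3)** [ENO, §§7–8; DN2] Given a homomorphism $g\mapsto\mathcal C_g$ to $\operatorname{Pic}(\mathcal B)$, choose module equivalences
$$\mu_{g,h}:\mathcal C_g\boxtimes_{\mathcal B}\mathcal C_h\to\mathcal C_{gh}.$$

- The two resulting equivalences for a triple $(g,h,k)$ differ by an element $\nu(g,h,k)\in\operatorname{Inv}(\mathcal B)$. This is a 3-cocycle. Modifying $\mu$ by a 2-cochain changes it by the coboundary.
- If $\nu=1$, choose isomorphisms $a_{g,h,k}$ between the two equivalences. The pentagon fails by a 4-cocycle $\omega:G^4\to\mathbb C^\times$. Rescaling $a$ changes it by the coboundary.
- If $\omega=1$, then $\bigoplus_g\mathcal C_g$ is a monoidal category. The isomorphisms $V\otimes X\cong X\otimes V$ defining the right actions make $\mathcal B$ central in it.

Each identity in (P3) involves finitely many group elements. The finiteness of the group, assumed in those references, plays no role in these statements. The action of $G$ on $\operatorname{Inv}(\mathcal B)$ is trivial by (G).

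### 3.2 The monoidal category

Let $\varphi:G\to\operatorname{Aut}^{br}(\mathcal B)$ be Borel. We make the tautological choices whenever a group argument is $1$. All cochains are then normalized, and normalized Borel cochains compute $H_b^*$ by the usual formulas.

By (P1), (P2) and Lemma 2.2, choose Azumaya algebras $A_g$, together with monoidal isomorphisms $\alpha^+\cong\alpha^-\circ\varphi_g$ on $\mathcal C_g=\mathcal B_{A_g}$, as Borel functions of $g$. By (P1), $A_g\otimes A_h$ is Morita equivalent to $A_{gh}$. Choose Morita contexts as Borel functions of $(g,h)$. They define $\mu_{g,h}$.

The cocycle $\nu$ is Borel, because each of its level sets is defined by the existence of an isomorphism between two bimodules that are Borel functions of $(g,h,k)$. By Lemma 2.1, a Borel modification of $\mu$ makes $\nu=1$.

Now choose the bimodule isomorphisms $a_{g,h,k}$ by Lemma 2.2. The scalar $\omega$ is the ratio of two proportional invertible matrices with Borel entries, so it is Borel. Since $H^4_b(G,\mathbb C^\times)=0$, a Borel rescaling of $a$ makes $\omega=1$. This constructs the monoidal category $\mathcal C$.

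### 3.3 Duals and the crossed braiding

Since $\mathcal C_h$ is invertible, $X\mapsto X\otimes-$ is an equivalence
$$\mathcal C_g\ \simeq\ \{\text{right }\mathcal B\text{-module functors }\mathcal C_h\to\mathcal C_{gh}\}.\tag{1}$$

For $X\in\mathcal C_g$, the exact functor $X\otimes-:\mathcal B\to\mathcal C_g$ has left and right adjoints, which are module functors. By (1), these adjoints come from objects of $\mathcal C_{g^{-1}}$, and their units and counits come from morphisms satisfying the duality identities. Thus $\mathcal C$ is rigid.

For $Y\in\mathcal C_h$, centrality of $\mathcal B$ makes $-\otimes Y:\mathcal C_g\to\mathcal C_{gh}$ a right module functor. By (1) there are an object $\varphi_gY\in\mathcal C_{ghg^{-1}}$ and a module isomorphism
$$c_{X,Y}:X\otimes Y\to\varphi_gY\otimes X,\qquad X\in\mathcal C_g.$$
This pair is unique up to unique isomorphism. Applied to tensor products in either variable, uniqueness supplies the isomorphisms $\varphi_g(Y\otimes Y')\cong\varphi_gY\otimes\varphi_gY'$ and $\varphi_{gg'}\cong\varphi_g\varphi_{g'}$ for which the hexagons hold. It also gives their coherence and the equivariance of $c$. This is the construction of [ENO, Theorem 7.12].

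For $V\in\mathcal B$, the double braiding $c_{X,V}c_{V,X}$ is an isomorphism $\alpha^+(V)\cong\alpha^-(\varphi_gV)$. Hence the action on $\mathcal B$ is $\partial\mathcal C_g$, as prescribed.

### 3.4 The ribbon structure

We first note the following.

**(U)** *A monoidal automorphism of $\mathrm{id}_{\mathcal C}$ that is trivial on $\mathcal B$ is trivial.*

Indeed, by (1) it is a scalar on each $\mathcal C_g$, and these scalars form a character of $G$.

Let $D$ be the double dual functor of $\mathcal C$. The pivotal structure $p_1$ of $\mathcal B$ makes $D|_{\mathcal C_g}$ a bimodule autoequivalence. It is therefore tensoring with an invertible object $z_g$ of $\mathcal Z(\mathcal B)$. As $D$ is monoidal, $g\mapsto z_g$ is a crossed homomorphism to a finite abelian group. By (G), the action on this group is trivial, and so is $z$.

We can thus choose bimodule isomorphisms $p_g:\mathrm{id}\to D|_{\mathcal C_g}$. Two module isomorphisms between the same module equivalences are proportional, so
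$$p_{gh}(X\otimes Y)=\beta(g,h)\,p_g(X)\otimes p_h(Y)$$
for a 2-cocycle $\beta:G^2\to\mathbb C^\times$.

We claim that $\beta$ can be made Borel. By duality and Yoneda's lemma, $p_g$ is equivalent to a natural isomorphism
$$r_{X,Y}:\operatorname{Hom}(X\otimes Y,\mathbf 1)\to\operatorname{Hom}(Y\otimes X,\mathbf 1),\qquad X\in\mathcal C_{g^{-1}},\ Y\in\mathcal C_g.$$
In these terms monoidality reads
$$r_{X,Y\otimes W}=r_{W\otimes X,Y}\circ r_{X\otimes Y,W}.\tag{2}$$
The bimodule condition is (2) with $Y$ or $W$ in $\mathcal B$. The linear duals of these Hom functors are right exact, so Lemma 2.2 gives a Borel choice of $r$. The failure of (2) is then Borel, which proves the claim. Since $H^2_b(G,\mathbb C^\times)=0$, rescaling gives a pivotal structure extending $p_1$. It is unique by (U).

The group of monoidal automorphisms of $\mathrm{id}_{\mathcal B}$ is finite, since it embeds in $\operatorname{Inv}(\mathcal Z(\mathcal B))$. By (U), $\mathcal C$ has finitely many pivotal structures. The group $G$ permutes them, so by (G) every $\varphi_g$ is pivotal.

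The right and left curls $\theta,\theta':X\to\varphi_gX$ are natural isomorphisms. Both satisfy the balancing identity, which expresses the curl of $X\otimes Y$ as the curls of $X$ and $Y$ followed by the double braiding. So $\theta^{-1}\theta'$ is a monoidal automorphism of the identity. It is trivial on the ribbon category $\mathcal B$, hence trivial by (U). Thus $\mathcal C$ is ribbon.

### 3.5 Uniqueness

Let $\mathcal C'$ be another extension with Borel data $(A',\mu',a')$. By (P1) and Lemma 2.2, choose a Borel family of module equivalences $\mathcal C_g\to\mathcal C'_g$. They intertwine $\mu$ and $\mu'$ up to a Borel 2-cocycle in $\operatorname{Inv}(\mathcal B)$, which Lemma 2.1 removes. After a Borel choice of intertwining isomorphisms, $a$ and $a'$ differ by a Borel 3-cocycle. The remaining structure is determined by §3.3 and (U). ∎

## 4. Graphs in the three-sphere

This section and the next adapt the methods of Lyubashenko [Ly], [DGGPR] and [BHMV] to flat bundles. That the neutral component controls the surgery data in every degree was observed, for Turaev–Viro theories, in [CGHP].

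### 4.1 Colored graphs

Let $T$ be a ribbon graph in an oriented 3-manifold, and $\xi$ a flat $G$-bundle on its complement. The action of $G$ gives a local system of categories with fibre $\mathcal C$. A *coloring* assigns to each oriented edge a flat section of this local system along its framing push-off, of degree equal to the meridian holonomy. It assigns a morphism to each coupon.

For example, a knot with meridian holonomy $g$ and longitude holonomy $h$ is colored by an object $X\in\mathcal C_g$ with an isomorphism $\varphi_hX\cong X$. Projective colors always exist: take the sum of the indecomposable projectives of $\mathcal C_g$. We call an edge *neutral* if its degree is $1$.

We use the evaluation functor $F$ of Turaev [Tu, Ch. VI], in the non-strict form of [TV]. It assigns a morphism of $\mathcal C$ to a colored graph in a box, with $\xi$ trivialized on the front face. It is invariant under isotopy, compatible with composition and tensor product, and linear in coupon colors. Changing the trivialization by $k\in G$ applies $\varphi_k$. Consequently, a linear relation between evaluations in a ball holds inside any larger graph. We call this a *local relation*.

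### 4.2 Integrals

Let $\mathcal L_g=\int^{X\in\mathcal C_g}X\otimes X^*\in\mathcal B$, with structure maps $\iota_X:X\otimes X^*\to\mathcal L_g$. The map $\iota_X$ is onto when $X$ is a projective generator of $\mathcal C_g$. For $Y\in\mathcal C_h$ define
$$j_Y:Y\otimes\mathcal L_g\otimes Y^*\to\mathcal L_{hg},\qquad j_Y(\mathrm{id}\otimes\iota_X\otimes\mathrm{id})=\iota_{Y\otimes X}.$$
Write $\mathrm{ev}_Y:Y\otimes Y^*\to\mathbf 1$ for the evaluation, which is onto if $Y\ne0$. Let $\varepsilon:P\to\mathbf 1$ be the projective cover of the unit.

We need four standard facts about the modular category $\mathcal B$ [Ly; DGGPR, §§2–4].

**(B1)** There is a nonzero integral $\Lambda_1:\mathbf 1\to\mathcal L_1$, unique up to scalar. It is characterized by $j_V(\mathrm{id}\otimes\Lambda_1\otimes\mathrm{id})=\Lambda_1\mathrm{ev}_V$ for all $V\in\mathcal B$. It is fixed by the antipode, so evaluating a knot with $\Lambda_1$ does not depend on the knot's orientation.

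**(B2)** The $\pm1$-framed unknots evaluated with $\Lambda_1$ are nonzero. We scale $\Lambda_1$ so that their values are $\delta^{\pm1}$.

**(B3)** The space $\operatorname{Hom}(\mathbf 1,P)$ is one-dimensional. A 0-framed meridian evaluated with $\Lambda_1$ acts on $P$ as $\eta\varepsilon$ for a nonzero $\eta:\mathbf 1\to P$. This defines $\eta$. On any other indecomposable projective $Q$ the meridian acts as zero, and $\operatorname{Hom}(\mathbf 1,Q)=\operatorname{Hom}(Q,\mathbf 1)=0$.

**(B4)** The projective objects carry a nondegenerate two-sided modified trace $t$. In particular $t_P(\eta\varepsilon)\ne0$.

For $f:\mathbf 1\to P\otimes P$, compute the modified trace of $f\circ(\varepsilon\otimes\varepsilon)$ by taking the partial trace on either side. By (B3) and (B4) this gives
$$(\varepsilon\otimes\mathrm{id})f=(\mathrm{id}\otimes\varepsilon)f.\tag{3}$$

**Lemma 4.1.** *The integral $\Lambda_1$ extends uniquely to a family $\Lambda_g:\mathbf 1\to\mathcal L_g$ such that*
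$$j_Y(\mathrm{id}\otimes\Lambda_g\otimes\mathrm{id})=\Lambda_{hg}\,\mathrm{ev}_Y\qquad(Y\in\mathcal C_h).\tag{4}$$
*This family is $G$-invariant.*

*Proof.* For $Y\in\mathcal C_g$ put $f_Y=j_Y(\mathrm{id}\otimes\Lambda_1\otimes\mathrm{id})$. Its mate $\hat f_Y:Y\to\mathcal L_g\otimes Y$ is natural in $Y$. By (B1), $\hat f_{Y\otimes V}=\hat f_Y\otimes\mathrm{id}_V$ for $V\in\mathcal B$. By (1), $\hat f_Y=\Lambda_g\otimes\mathrm{id}_Y$ for a unique $\Lambda_g$. Equivalently, $f_Y=\Lambda_g\mathrm{ev}_Y$.

To prove (4), choose $0\ne X\in\mathcal C_g$ and precompose with the epimorphism $\mathrm{id}_Y\otimes\mathrm{ev}_X\otimes\mathrm{id}_{Y^*}$. Both sides become $f_{Y\otimes X}$.

The families satisfying (4) thus form a one-dimensional space. The group $G$ acts on it through the canonical isomorphisms $\varphi_k\mathcal L_g\cong\mathcal L_{kgk^{-1}}$, and this action is trivial by (G). ∎

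In particular, the rule in (B3) assigning $\eta$ to a projective cover $(P,\varepsilon)$ is $G$-equivariant.

### 4.3 The renormalized evaluation

A graph is *admissible* if it has an edge with projective color. A *tail* is an edge colored by $P$ that ends in the coupon $\varepsilon$. Its free end can be dragged anywhere by isotopy. If $Q$ is projective, then $\varepsilon\otimes\mathrm{id}_Q:P\otimes Q\to Q$ splits. So a local relation lets us grow any number of tails from a projective edge, and remove those we do not use.

Let $T\subset S^3$ be admissible. Choose a tail, growing one if necessary, and delete a small ball around its end. The rest evaluates to a morphism $\mathbf 1\to P$, which we write as $F'(T)\,\eta$.

The number $F'(T)$ does not depend on the trivialization, by equivariance of $\eta$. Two choices of tail can be made simultaneously. Deleting a ball containing both ends gives a morphism $\mathbf 1\to P\otimes P$, and (3) shows that the two values agree.

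Thus $F'$ is an isotopy and gauge invariant. It respects local relations whenever part of a projective edge lies outside the ball in question.

**Lemma 4.2.** *Suppose that the two outputs of a coupon $f:W\to X\otimes X^*$, with $X\in\mathcal C_g$, are joined by an edge. Suppose that the holonomy along the resulting framed loop is trivial, and that some other edge is projective. With the bundle and the other colors fixed, $F'$ depends on $(X,f)$ only through $\iota_Xf:W\to\mathcal L_g$.*

*Proof.* Compute $F'$ with a tail grown from the other edge, and isotope the coupon to the bottom of the diagram. The evaluation has the form
$$\Gamma_X\circ(f\otimes\mathrm{id}_{W^*})\circ\mathrm{coev}_W,\qquad \Gamma_X:X\otimes X^*\otimes W^*\to P.$$
A morphism $X\to X'$ slid along the loop returns unchanged, since the holonomy is trivial. So $\Gamma_X$ is dinatural in $X$ and factors through $\iota_X\otimes\mathrm{id}$. ∎

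### 4.4 Surgery components

Let $T$ be admissible and let $L$ be a disjoint, uncolored framed link. Let $\xi$ be a flat bundle on $S^3\setminus(T\cup L)$ with trivial holonomy along the framed longitudes of $L$.

Color each component $K$ of $L$ as follows. Orient it, and draw a short arc of it as a cup, to be read as $X\otimes X^*$. Let $g$ be its degree. Bring a new tail to the cup from below. Since $P$ is projective, there are $X\in\mathcal C_g$ and
$$\lambda:P\to X\otimes X^*\qquad\text{with}\qquad\iota_X\lambda=\Lambda_g\varepsilon.$$
Replace the cup and the end of the tail by the coupon $\lambda$, and color $K$ by $X$. Let $F'(T\cup L)$ be the value of the resulting graph.

**Proposition 4.3.** *This value is independent of all choices. It is unchanged by sliding an edge of $T$, or another component of $L$, over $K$.*

The bundle is transported under a slide by regarding the slide as an isotopy in the manifold obtained by surgery on $K$.

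*Proof.* First keep the orientations fixed. Lemma 4.2 gives independence of $(X,\lambda)$, and Lemma 4.1 gives independence of the local trivialization.

To compare two tails, bring both to the cup. The coupons $\lambda\otimes\varepsilon$ and $\varepsilon\otimes\lambda$ have the same composite $\Lambda_g(\varepsilon\otimes\varepsilon)$ with $\iota_X$, so Lemma 4.2 applies. Moving the cup along $K$ is an isotopy followed by a change of tail.

*Slides.* A component of $L$ that is to be slid may be colored first. So it suffices to slide an edge colored by some $Y\in\mathcal C_h$. After an isotopy, the slide is planar in a thickened annulus around $K$ and takes place on the side where the tail arrives. Replacing $Y$ by $Y^*$ accounts for the two orientations of the edge.

If $K$ has degree $g$ after the slide, it has degree $hg$ before. After the slide, the two parallel strands form one strand colored by $Y\otimes X$, with coupon $\mathrm{id}_Y\otimes\lambda\otimes\mathrm{id}_{Y^*}$. By (4),
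$$\iota_{Y\otimes X}(\mathrm{id}\otimes\lambda\otimes\mathrm{id})=\Lambda_{hg}\,\mathrm{ev}_Y\,(\mathrm{id}\otimes\varepsilon\otimes\mathrm{id}).$$
The right side is the corresponding morphism before the slide, when $Y$ forms a small cap next to $K$. The bundles agree outside the thickened annulus. Lemma 4.2 proves invariance.

*Orientation.* Any component $K$, say of degree $g$, can be made neutral as follows. Bring another tail near $K$ and choose $0\neq Y\in\mathcal C_g$. By projectivity, $\varepsilon=\mathrm{ev}_Y\circ s$ for some $s:P\to Y\otimes Y^*$. This local relation creates a $Y$-colored cap. Sliding the cap over $K$ makes $K$ neutral.

The bundle is now trivial near $K$. By (B1) and Lemma 4.2 we may reverse its orientation. Then slide the cap back and remove it. ∎

## 5. Proof of Theorem B

### 5.1 Closed manifolds

We handle the usual framing anomaly with $p_1$-structures, as in [BHMV]. Fix $\kappa$ with $\kappa^3=\delta$.

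Let $M$ be closed and connected, with a $p_1$-structure $\alpha$, an admissible graph $T$, and a flat bundle $\xi$ on $M\setminus T$. Present $M$ by surgery on $L\subset S^3$, with $T$ outside the surgery tori. The framed longitudes of $L$ bound discs in $M\setminus T$, so they have trivial holonomy. Let $W_L$ be the associated 4-manifold and $p_1(W_L,\alpha)$ its relative Pontryagin number. Set
$$Z(M,T,\xi)=\kappa^{-p_1(W_L,\alpha)}F'(T\cup L).$$

We use Kirby's theorem in its relative form (see [Tu, Ch. VII]). Every orientation-preserving diffeomorphism between two surgery presentations of $(M,T)$ is induced, up to isotopy, by isotopies, slides over surgery components, and addition or deletion of split $\pm1$-framed unknots.

Slides preserve $F'$ by Proposition 4.3. A split $\pm1$-framed unknot is neutral, because its longitude has trivial holonomy. It therefore multiplies $F'$ by $\delta^{\pm1}$, while changing $p_1$ by $\pm3$. Hence $Z$ is an invariant. Extend it multiplicatively to disjoint unions.

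Every closed connected $M$ has a canonical $p_1$-structure, with $p_1(W_L,\alpha)=3\operatorname{sign}W_L$. It gives the number in Theorem B(1). For trivial $\xi$, our formula is that of [DGGPR] with $t_P(\eta\varepsilon)=1$. This proves part 1.

In the next lemma, $p_1$-structures are extended over the traces of the surgeries.

**Lemma 5.1.**

(a) *If $M_K$ is obtained from $M$ by surgery on a framed knot $K$, then $Z(M_K,T)=Z(M,T\cup K)$, with $K$ colored as in §4.4.*

(b) *Suppose that an embedded sphere meets $T$ in one point, colored by an indecomposable projective $Q$. If $Q\not\cong P$, then $Z=0$. If $Q=P$, then $Z$ is unchanged by cutting along the sphere, gluing in two balls, and ending the cut edge with $\varepsilon$ and $\eta$.*

*Proof.* (a) If $L$ presents $M$, then $L\cup K$ presents $M_K$.

(b) The edge is neutral, because the punctured sphere is simply connected.

Suppose the sphere separates. Present the two summands in disjoint balls, and grow the tails for each summand on its own side. The two sides evaluate to morphisms $\mathbf 1\to Q$ and $Q\to\mathbf 1$. These vanish unless $Q\cong P$. For $Q=P$ they are $a\eta$ and $b\varepsilon$, and the evaluation is $ab$ both before and after cutting.

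Suppose the sphere does not separate. There is a presentation $L\cup O$ in which $O$ is a 0-framed meridian of the edge and $L$ presents the cut manifold. Make $O$ neutral by sliding a cap over it, as in Proposition 4.3. The bundle now extends over a ball containing the disc bounded by $O$, so (B3) applies there. It gives zero if $Q\not\cong P$. Otherwise it deletes $O$ and replaces the edge by $\eta\varepsilon$. Pull the cap back through the resulting gap and remove it.

In both cases the signature, and hence the $p_1$ correction, is unchanged. ∎

### 5.2 The TQFT

The objects of the *admissible cobordism category* are closed oriented surfaces with a $p_1$-structure and a flat $G$-bundle. A morphism is a cobordism with a $p_1$-structure, a possibly empty colored graph in its interior, and a flat bundle on the graph complement extending those on the boundary. As in [DGGPR], each component disjoint from the incoming boundary must contain a projective edge.

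We suppress bundles from the notation. Let $\mathcal V(\Sigma)$ be the span of all morphisms $M:\emptyset\to\Sigma$, modulo the relations
$$\sum a_i[M_i]=0\quad\text{whenever}\quad\sum a_iZ(M'\circ M_i)=0\ \text{ for all }M':\Sigma\to\emptyset.$$
Composition makes $\mathcal V$ a functor, with $\mathcal V(\emptyset)=\mathbb C$. Local relations and Lemma 5.1 hold in $\mathcal V(\Sigma)$, since they hold in every closure. A change of $p_1$-structure relative to the boundary multiplies a vector by a power of $\kappa$.

*Monoidality.* Disjoint union gives a natural symmetric map
$$\mathcal V(\Sigma)\otimes\mathcal V(\Sigma')\to\mathcal V(\Sigma\sqcup\Sigma').$$
It is well defined, because gluing in one of the two manifolds turns a test cobordism for the union into one for the other surface. It is injective, because disjoint unions of test cobordisms separate the vectors of the tensor product.

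For surjectivity, choose handlebodies $H_1,\dots,H_m$ bounding the components of the surface, and take any vector $[M]$.

1. Every component of $M$ has a projective edge. From it we can grow an $\varepsilon$-end, and also an $\eta$-end, since projectives are injective. By Lemma 5.1(b), read backwards, we may assume $M$ is connected.
2. Connected oriented 3-manifolds with the same boundary are related by surgery on a link. By Lemma 5.1(a), we may assume that the underlying manifold is $H_1\#\cdots\#H_m$.
3. Push a projective edge across a connected sum sphere, and fuse all strands crossing that sphere into one. Its color is projective. Decompose it into indecomposables and apply Lemma 5.1(b). Do this for each sphere.

This expresses $[M]$ as a linear combination of admissible graphs in $H_1\sqcup\dots\sqcup H_m$, which proves surjectivity.

*Finite dimension.* For connected $\Sigma$, admissible graphs in one handlebody $H$ span $\mathcal V(\Sigma)$. Choose discs cutting $H$ into a ball. As in step 3, we may assume that each disc meets the graph once, in an indecomposable projective color. Its degree is fixed by the bundle on $\Sigma$.

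Replace the contents of the ball by one coupon. The graph is now a spine of $H$, so the bundle on its complement is determined by that on $\Sigma$. There are finitely many edge colors, and the coupon ranges over a finite-dimensional space. For $\Sigma=S^2$, the definition of $F'$ shows that the graph joining $\eta$ to $\varepsilon$ spans. This proves part 2.

### 5.3 Manifolds without a graph

Suppose $\mathcal C_g$ is semisimple. Its simple objects $X$ are projective, and $\mathcal L_g=\bigoplus_XX\otimes X^*$. Hence
$$\Lambda_g=\sum_Xd(X)\,\iota_X\mathrm{coev}_X$$
for some numbers $d(X)$. By Lemma 4.2, coloring a surgery component of degree $g$ as in §4.4 is equivalent to coloring it by the formal sum $\Omega=\sum_Xd(X)X$. This sum is admissible on its own.

Let $\xi$ be a flat bundle on $M$, and let $J\subset M$ be an oriented framed knot whose holonomy $g$ has $\mathcal C_g$ semisimple. Let $J'\subset M_J$ be the dual knot, framed so that surgery on it gives back $M$. Its meridian has holonomy $g^{\pm1}$ and its longitude has trivial holonomy. Define
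$$Z(M,\xi)=Z(M_J,J'_\Omega,\xi).$$

Two choices $J_1,J_2$ can be made disjoint. Lemma 5.1(a) then gives
$$Z(M_{J_1},J'_{1,\Omega})=Z(M_{J_1\cup J_2},J'_{1,\Omega}\cup J'_{2,\Omega})=Z(M_{J_2},J'_{2,\Omega}).$$
So the value is independent of $J$. This proves part 3. ∎

### 5.4 State spaces

**Proposition 5.2.** *Suppose a connected surface $\Sigma$ has a pants decomposition with holonomies $g_e$ for which every $\mathcal C_{g_e}$ is semisimple. Then*
$$\mathcal V(\Sigma,\xi)\cong\bigoplus_{(X_e)}\ \bigotimes_v\operatorname{Hom}(\mathbf 1,X_{v,1}\otimes X_{v,2}\otimes X_{v,3}).$$
*Here $(X_e)$ runs over simple colorings of the dual trivalent graph, and $X_{v,i}$ are the outgoing colors transported to the vertex $v$. Moreover, $Z(S^1\times\Sigma,\xi)=\dim\mathcal V(\Sigma,\xi)$.*

*Proof.* Let $H$ be the handlebody in which the pants curves bound discs. Coloring its spine maps the right side to $\mathcal V(\Sigma,\xi)$. The argument of §5.2 shows that this map is onto.

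For injectivity, pair with the mirror handlebody, colored by simple objects $X'_e$ and by vertex morphisms to $\mathbf 1$. Each doubled disc is a sphere with total color $X_e\otimes (X'_e)^*$. The multiplicity of $P$ in this projective object is $\dim\operatorname{Hom}(X_e,X'_e)$.

By Lemma 5.1(b), the pairing vanishes unless the colorings agree. If they agree, cutting each sphere inserts a nonzero multiple of $\mathrm{coev}\circ\mathrm{ev}$. What remains is one theta graph in $S^3$ for each vertex. Its value is the pairing $F'$ between $\operatorname{Hom}(\mathbf 1,Q)$ and $\operatorname{Hom}(Q,\mathbf 1)$ for a projective $Q$. Decomposing $Q$ and using (B3) shows that this pairing is nondegenerate. This proves injectivity.

Finally, perform the construction of §5.3 on a pants curve inside $\Sigma\times[0,1]$. The resulting cobordism acts as the identity, by Lemma 5.1(a). It contains a projective edge, so it also defines a vector in $\mathcal V(\Sigma)\otimes\mathcal V(-\Sigma)$. This vector is a coevaluation for the pairing given by the cylinder. Closing it up gives the trace of the identity. The product $p_1$-structure on $S^1\times\Sigma$ is the canonical one, since it extends over $S^1\times H$, which has signature zero. ∎

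## 6. Proof of Theorem C

### 6.1 The action

Let $\mathcal U$ be the category of finite-dimensional type 1 modules of Lusztig's divided power algebra. We use the following standard facts [Lu, Ly, AG, DEN].

- The category $\mathcal B=u$-mod is modular, and restriction $\mathcal U\to\mathcal B$ is braided.
- Some $Q\in\mathcal U$ restricts to a projective generator. One can take the sum of the restricted simple modules, tensored with the Steinberg module and its dual.
- For $V,W\in\mathcal U$, the space $\operatorname{Hom}_u(V,W)$ is the Frobenius pullback of a rational $G$-module. Composition and tensor product are equivariant, and morphisms of $\mathcal U$ are invariant.

Let $\mathcal B^0\subset\mathcal B$ be the full subcategory on the objects of $\mathcal U$. Define $\varphi_g$ on $\mathcal B^0$ to fix objects and to act by $g$ on morphisms. It extends by right exactness to a braided autoequivalence of $\mathcal B$.

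Present $\mathcal B$ by the algebra $\operatorname{End}_u(Q)$, and its tensor product by the bimodule $\operatorname{Hom}_u(Q,Q\otimes Q)$. The functor $\varphi_g$ and its tensor structure are given by the action of $g$ on these two spaces. This action is algebraic, so $\varphi$ is Borel. Let $\mathcal C$ be the extension given by Theorem A.

### 6.2 Identification of the components

The algebra $U$ is free of rank $\ell^{\dim G}$ over a central Hopf subalgebra $\mathcal O(G^*)$, and $U_1=u$ [DK, DKP]. Put $\mathcal D_x=U_x$-mod. Then $\bigoplus_x\mathcal D_x$ is a rigid, faithfully $G^*$-graded category with neutral component $\mathcal B$.

Each $\mathcal D_x$ is an exact invertible bimodule category. Indeed, choose $0\ne X\in\mathcal D_x$ and let $A={}^*X\otimes X$. The functor ${}^*X\otimes-$ is exact and faithful, so the Barr–Beck theorem identifies $\mathcal D_{xy}$ with the $A$-modules in $\mathcal D_y$, for every $y$. Hence $\mathcal D_x\boxtimes_{\mathcal B}\mathcal D_y\simeq\mathcal D_{xy}$.

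The universal $R$-matrix is a Cartan factor times a product, over the positive roots, of series $\sum_nb_nE_\beta^{(n)}\otimes F_\beta^n$. The coefficients $b_n$ are Laurent polynomials in the quantum parameter, and the divided power can be put on either factor. So $R$ and $R_{21}^{-1}$ specialize to $U$-linear isomorphisms
$$c^\pm_{V,X}:V\otimes X\to X\otimes V,\qquad V\in\mathcal U,\ X\in\mathcal D_x.$$
They are natural and multiplicative in both variables. For $x=1$ they are $c_{V,X}$ and $c_{X,V}^{-1}$.

If $V$ is a Frobenius pullback, only weights and exponents divisible by $\ell$ contribute. The second leg of the $R$-matrix then lies in $\mathcal O(G^*)$, and
$$c^\pm(v\otimes w)=w\otimes x_\pm^{-1}v.\tag{5}$$
This is the standard identification of $G^*$ with the pairs $(x_+,x_-)$ in opposite Borel subgroups whose torus parts are inverse to each other [DKP, DL]. The image of $\pi$ is the big cell.

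For $V,W\in\mathcal U$, the evaluation $\operatorname{Hom}_u(V,W)\otimes V\to W$ is a morphism of $\mathcal U$. Naturality with respect to it, together with (5), gives
$$c^\pm_{W,X}\circ\big((x_\pm f)\otimes\mathrm{id}\big)=(\mathrm{id}\otimes f)\circ c^\pm_{V,X}\qquad\text{for }f\in\operatorname{Hom}_u(V,W).$$
Thus $c^\pm$ define isomorphisms $\varphi_{x_\pm}(V)\otimes X\cong X\otimes V$ that are natural on $\mathcal B^0$. They extend to $\mathcal B$ by right exactness. Multiplicativity says that they are monoidal isomorphisms of module functors on $\mathcal D_x$:
$$\alpha^+(\varphi_{x_+}V)\ \cong\ (-\otimes V)\ \cong\ \alpha^-(\varphi_{x_-}V).\tag{6}$$

Hence $\partial\mathcal D_x=\varphi_{\pi(x)}$. By (P1) there is a left module equivalence $\Phi_x:\mathcal D_x\to\mathcal C_{\pi(x)}$. By (6) it satisfies $\Phi_x(X\otimes V)\cong\Phi_x(X)\otimes\varphi_{x_+}V$.

Since $\pi(xy)=\pi(x)\,x_+\pi(y)x_+^{-1}$, both $\Phi_{xy}(X\otimes Y)$ and $\Phi_xX\otimes\varphi_{x_+}\Phi_yY$ define left module equivalences $\mathcal D_x\boxtimes_{\mathcal B}\mathcal D_y\to\mathcal C_{\pi(xy)}$. They differ by an invertible $u$-module. On such a module $E_i=F_i=0$ and $K_i^2=K_i^\ell=1$, so it is trivial. This proves part 1.

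*Remark.* Under these equivalences, the crossed braiding carries tensor products over $(x,y)$ to tensor products over $(y',x')$, where
$$\pi(y')=x_-\pi(y)x_-^{-1},\qquad y'x'=xy.$$
Up to conventions, this is the generically defined braiding of $G^*$ in [Re, Ga, KR], whose formal counterpart is the subject of [GH]. In $\mathcal C$ the braiding is defined for all objects.

### 6.3 Regular semisimple holonomy

Let $N$ be the number of positive roots, so $\dim G=r+2N$. Let $g$ be regular semisimple. Since $\mathcal C_g\simeq\mathcal C_{kgk^{-1}}$, we may assume that $g=\pi(x)$ with $x_\pm$ in the maximal torus.

Then $E_\beta^\ell=F_\beta^\ell=0$ and $K_\beta^{2\ell}\ne1$ in $U_x$, for all positive roots $\beta$. By the irreducibility criterion of [DK, §3], the $\ell^r$ baby Verma modules, each of dimension $\ell^N$, are simple and pairwise non-isomorphic. The sum of the squares of their dimensions is $\dim U_x$. So $U_x$ is semisimple, which proves part 2.

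Let $u^0\subset u$ be the Cartan subalgebra, and let $I=u\otimes_{u^0}\mathbb C$. This is a projective module of dimension $\ell^{2N}$. We claim that
$$X\otimes X^*\cong I\tag{7}$$
for every simple $X\in\mathcal C$ of regular semisimple degree.

First let $X$ be one of the baby Verma modules above, with highest vector $v$ and dual lowest vector $v^*$. The vector $v\otimes v^*$ has weight zero. Applying the $E_i$ to it gives $v\otimes X^*$, and then applying the $F_i$ gives all of $X\otimes X^*$. So $I$ surjects onto $X\otimes X^*$, and the dimensions agree.

The object $X\otimes X^*$ is an internal End, so it is preserved by every $\Phi_x$. Also $\varphi_kI\cong I$, because $G$ acts trivially on the finite set of indecomposable projectives. This proves (7). It follows as well that all simple $U_x$-modules have dimension $\ell^N$ whenever $\pi(x)$ is regular semisimple.

Now let $g$, $h$ and $gh$ be regular semisimple, and let $X\in\mathcal C_g$ and $Y\in\mathcal C_h$ be simple. Write $X\otimes Y=\bigoplus_Wm_WW$, summed over the $\ell^r$ simple objects of $\mathcal C_{gh}$.

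After a simultaneous conjugation, $g$ and $gh$ lie in the big cell. Part 1 and a dimension count then give $\sum m_W=\ell^N$. By (7), applied to $X^*$ and $Y$,
$$\sum m_W^2=\dim\operatorname{Hom}(X^*\otimes X,\,Y\otimes Y^*)=\dim\operatorname{End}_u(I)=\ell^{2N-r}.$$
The last equality counts the Poincaré–Birkhoff–Witt basis vectors of $I$ of weight zero modulo $\ell$. They form the kernel of a surjection $(\mathbb Z/\ell)^{2N}\to(\mathbb Z/\ell)^r$.

These two sums give equality in the Cauchy–Schwarz inequality, so every $m_W$ equals $\ell^{N-r}$. (For generic modules this multiplicity is due to [DPRR].)

A pants decomposition in genus $n$ has $3n-3$ curves and $2n-2$ pairs of pants. Proposition 5.2 gives
$$Z(S^1\times\Sigma,\xi)=\dim\mathcal V(\Sigma,\xi)=\ell^{r(3n-3)}\,\ell^{(N-r)(2n-2)}=\ell^{(n-1)\dim G}.$$
This proves part 3. ∎
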